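# Generalized Polynomial Partitioning in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any $n$ semi-algebraic sets of dimension $g$ and constant complexity in $\mathbb R^d$, Guth's theorem provides a polynomial $P$ of degree at most $D$ such that every cell of $\mathbb R^d\setminus Z(P)$ meets $O(n/D^{d-g})$ of the sets. Agarwal, Aronov, Ezra, and Zahl computed such a polynomial in expected time $O(n\operatorname{poly}(D)+e^{\operatorname{poly}(D)})$, and asked whether the exponential term is necessary. We give a deterministic algorithm that attains Guth's bound in $n(D\tau\log n)^{O(1)}$ bit operations, where $\tau$ is the bit size of the input coefficients. For arbitrary real coefficients, we give a real RAM algorithm with expected time $nD^{O(1)}$ that loses a factor $O(\log D)$ in the degree. We also show that $\mathbb R^d$ can be covered by $O(r^d\log^{2d+1}r)$ sets of *constant complexity*, each crossed by at most $n/r$ input sets. This is optimal up to the logarithmic factor in every dimension.

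## 1 Introduction

Let $\mathcal S$ be a collection of $n$ semi-algebraic sets in $\mathbb R^d$, each of dimension at most $g<d$ and of *complexity* at most $b$, that is, defined by at most $b$ polynomials of degree at most $b$. The *cells* of a nonzero polynomial $P$ are the connected components of $\mathbb R^d\setminus Z(P)$. Guth [14] showed that for every $D$ there is a $P$ of degree at most $D$ whose cells each meet $O(n/D^{d-g})$ members of $\mathcal S$. This bound is optimal. The proof is topological and does not indicate how to find $P$.

We regard $d$ and $b$ as constants, and all implicit constants and exponents may depend on them. A set $S$ *crosses* a set $\Delta$ if it meets $\Delta$ without containing it.

**Related work.** For points, the partitioning theorem is due to Guth and Katz [15], and Agarwal, Matoušek, and Sharir [3] gave an algorithm polynomial in $n$ and $D$. For curves in $\mathbb R^3$, Aronov, Ezra, and Zahl [5] constructed a substitute that is not the partition of a single polynomial. The general case was treated by Agarwal, Aronov, Ezra, and Zahl [1]. They search for Guth's polynomial by quantifier elimination on a random sample, in expected time $O(n\operatorname{poly}(D)+e^{\operatorname{poly}(D)})$ on the real RAM. Their first open problem asks for an algorithm polynomial in both $n$ and $D$. To our knowledge their bound has not been improved.

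The same paper gives a multi-level partition of all of $\mathbb R^d$, in which the crossing number drops by a constant factor. Iterating it reduces the crossing number to $n/r$ with $O(r^{d+\varepsilon})$ regions, whose complexity grows with $r$. Regions of constant complexity come from vertical decompositions [9, 18], which for $d\ge4$ give $O(r^{2d-4+\varepsilon})$ regions. Improving the bound on vertical decompositions for $d\ge5$ is a long-standing problem; see [2].

**Our results.**

- ***Guth's bound in polynomial time*** (Theorem 3.5). If the input coefficients are $\tau$-bit integers, a polynomial attaining Guth's bound can be computed deterministically in $n(D\tau\log n)^{O(1)}$ bit operations. This answers the question of [1] in the bit model. The proof does not use Guth's theorem or any Borsuk–Ulam argument.
- ***Arbitrary real input*** (Theorem 4.3). On the real RAM, the same crossing bound is attained with degree $O(D\log D)$ in expected time $nD^{O(1)}$. We have not been able to remove this logarithm in that model.
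- ***Regions of constant complexity*** (Theorem 5.4). In expected time $nr^{O(1)}$ we cover $\mathbb R^d$ by $O(r^d\log^{2d+1}r)$ constant-complexity sets, each crossed by at most $n/r$ input sets. The sets may overlap and need not be connected, so this does not bound the size of vertical decompositions.

The first two algorithms map $\mathbb R^d$ into a sphere by a tuple of polynomials. The tuple is chosen so that no small cap meets the images of many input sets. We then construct a polynomial each of whose cells maps into one cap.

Several ingredients have precedents. Our condition on the tuple is a relaxed form of radial isotropic position [12] and of Brascamp–Lieb scaling [13]; for points, strongly polynomial scaling algorithms are known [10]. Condition (2) below and the use of colored peak polynomials are modeled on balanced embeddings and peak sections in complex geometry [11]. Section 4 uses the Wronskian subspace designs of Guruswami and Kopparty [16]. Such designs were connected to discrete Brascamp–Lieb inequalities in [8], and robust designs are studied in [4]. Lemma 5.2 is a variant of the isolation lemma [20].

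## 2 Preliminaries

### 2.1 Real algebraic geometry and sampling

We use the following standard results.

**Proposition 2.1** ([7]). *Given $s$ polynomials of degree at most $t$ in $O(1)$ variables, one can perform quantifier elimination, describe the connected components of all sign conditions, and compute an algebraic point in each, using $(st)^{O(1)}$ arithmetic operations. For $\tau$-bit integer coefficients this takes $(st\tau)^{O(1)}$ bit operations.*

**Proposition 2.2** ([6, 7]). *Any $s\ge e$ polynomials of degree at most $t$ in $e$ variables realize $O(st)^e$ sign conditions. If $Z\subseteq\mathbb R^d$ has constant complexity and dimension $e$, and $\deg F\le t$, then $Z\cap\{F>0\}$ has $O(t^e)$ connected components.*

**Proposition 2.3** (see [17]). *Consider a range space of VC dimension $v$ with a probability measure. With probability at least $0.9$, a sample of size $O((v/\varepsilon)\log(2/\varepsilon))$ meets every range of measure at least $\varepsilon$. With the same probability, a sample of size $(v/\varepsilon)^{O(1)}$ estimates the measure of every range to within $\varepsilon$.*

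### 2.2 Lattices

Let $\mathcal E\subset\mathbb R^r$ be an ellipsoid centered at the origin, possibly of lower dimension, whose linear span is spanned by integer points. Give this span the Euclidean norm whose unit ball is $\mathcal E$, and put
$$\chi(\mathcal E)=-\log\operatorname{covol}(\mathbb Z^r\cap\operatorname{span}\mathcal E),\qquad \chi(\{0\})=0 .$$

**Lemma 2.4.** *If $\kappa\ge1$ and the integer points of $\kappa\mathcal E$ span $\operatorname{span}\mathcal E$, then $\chi(\mathcal E)=\log|\mathcal E\cap\mathbb Z^r|\pm O(r\log(2\kappa r))$.*

*Proof.* The lattice has a fundamental domain inside $\kappa r\mathcal E$. Hence $\mathcal E$ contains at most $\operatorname{vol}((\kappa r+1)\mathcal E)/\operatorname{covol}$ lattice points. Conversely, some translate of $\mathcal E/2$ contains at least $\operatorname{vol}(\mathcal E/2)/\operatorname{covol}$ lattice points, and their differences lie in $\mathcal E$. ∎

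Given a lattice of rank $k$ and a rational Euclidean norm, the LLL algorithm [19] computes in polynomial time a basis with $\prod_j\|e_j\|\le 2^{k^2}\operatorname{covol}$.

## 3 Computing a Generalized Polynomial Partition

Fix an integer $E\ge1$, which will be a constant fraction of $D$. Let $V$ be the space of $d$-variate polynomials of degree at most $E$. We identify it with $\mathbb R^N$, where $N=\binom{E+d}{d}$.

### 3.1 The subspace associated with a set

**Lemma 3.1.** *There is an $h=O(E^g)$ with the following property. For each $S\in\mathcal S$ one can compute, in $E^{O(1)}$ operations, a linear map $R_S\colon V\to\mathbb R^h$ whose kernel consists of polynomials vanishing on $S$. For integer input, $R_S$ is an integer matrix computed in $(E\tau)^{O(1)}$ bit operations.*

*Proof.* For each set $J$ of $g+1$ coordinates, compute a quantifier-free description of the projection of $S$ to $\mathbb R^J$. The projection has empty interior. Therefore the product $f_J$ of the nonzero polynomials in its description vanishes on it. All the $f_J$ have degree at most some constant $\kappa$.

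Let $I_S\subseteq V$ be spanned by the multiples of the $f_J$ of degree at most $E$. Fix a graded monomial order. A monomial with $g+1$ exponents that are at least $\kappa$ is divisible by the leading monomial of some $f_J$. Modulo $I_S$, it is thus a combination of smaller monomials. Only $O(E^g)$ monomials are not of this kind, so $\dim V/I_S=O(E^g)$. Take any $R_S$ with kernel $I_S$. ∎

Let $p=(p_1,\dots,p_k)$ be a nonzero tuple in $V$, and write $\hat p(x)=p(x)/|p(x)|$ when $p(x)\ne0$. Let $B_S$ be the matrix with rows $R_Sp_j$. Let $L_S\subseteq\mathbb R^k$ be its column space, and let $\Pi_S$ be the orthogonal projection onto $L_S$. Evaluation at a point $x\in S$ factors through $R_S$, so $p(x)\in L_S$.

Fix a constant integer $m\ge2$ with $32m^d(0.96)^{m-2}\le1$, and put $\Lambda=8m^d$. Let $B_0$ be the matrix whose $k^m$ rows are the coefficient vectors of the products $p_{j_1}\cdots p_{j_m}$. It has $\binom{mE+d}{d}\le m^dN$ columns. Its column space $L_0\subseteq(\mathbb R^k)^{\otimes m}$ consists of symmetric tensors and contains every $p(x)^{\otimes m}$. Let $\Pi_0$ be the orthogonal projection onto $L_0$, and define a symmetric $k\times k$ matrix $\rho$ by
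$$u^T\rho u=\operatorname{tr}\big(\Pi_0\,(uu^T\otimes I\otimes\dots\otimes I)\big).$$
We call $p$ *balanced* if $k\le N$ and
$$\sum_{S\in\mathcal S}\Pi_S\preceq\frac{8nh}{N}\,I,\tag{1}$$
$$\rho\preceq\Lambda I.\tag{2}$$

### 3.2 From a balanced tuple to a partition

Condition (1) limits the number of input sets that meet a cap. Condition (2) limits how the caps can cluster, as the next lemma shows.

**Lemma 3.2.** *Assume (2), and let $y_1,\dots,y_s$ be values of $\hat p$ with $|\langle y_i,y_j\rangle|\le0.96$ for $i\neq j$. Then $\sum_jy_jy_j^T\preceq2\Lambda I$.*

*Proof.* We use induction on $s$. For each $i$, the induction hypothesis applied to the other $s-1$ vectors gives
$$\sum_{j\ne i}|\langle y_i,y_j\rangle|^m\le(0.96)^{m-2}\cdot2\Lambda\le\tfrac12 .$$
By Gershgorin's theorem, the Gram matrix of the unit vectors $y_j^{\otimes m}$ has norm at most $3/2$. These vectors lie in $L_0$, so $\sum_jy_j^{\otimes m}(y_j^{\otimes m})^T\preceq\frac32\Pi_0$. Taking the trace against $uu^T\otimes I\otimes\dots\otimes I$ yields $\sum_j\langle u,y_j\rangle^2\le\frac32u^T\rho u$. ∎

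**Proposition 3.3.** *Given a balanced tuple with rational coefficients, one can compute in polynomial time a nonzero polynomial $P$ of degree $O(E)$, each of whose cells meets at most $11nh/N$ members of $\mathcal S$.*

*Proof.* We first build a list of rational unit vectors $w_1,w_2,\dots$. Using Proposition 2.1, look for a point $x$ with $p(x)\neq0$ and $\langle\hat p(x),w_j\rangle^2<0.9$ for all vectors already on the list. If there is one, append a rational unit vector within distance $1/(100N)$ of $y=\hat p(x)$, using $O(\log 2N)$ bits per coordinate.

The vectors $y$ found in this way satisfy the hypothesis of Lemma 3.2. Taking traces in its conclusion shows that the process stops after $s\le2\Lambda N$ rounds. Moreover, for every unit vector $u$,
$$\sum_j\langle u,w_j\rangle^2\le4\Lambda+2s/(100N)^2\le5\Lambda.\tag{3}$$

Join $w_i$ and $w_j$ if $\langle w_i,w_j\rangle^2\ge1/4$. By (3) this graph has degree less than $20\Lambda$, so we can greedily color it properly with at most $20\Lambda$ colors. The closed sets $C_j=\{v:|v|=1,\ \langle v,w_j\rangle^2\ge3/4\}$ have angular radius $\pi/6$ about $\pm w_j$. Within one color class they are therefore pairwise disjoint.

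Fix a constant $q$ with $5\Lambda(3/4)^{q-1}<(4/5)^q$. For each color $c$ that is used, put
$$P_c(x)=\sum_{j\text{ of color }c}\langle w_j,p(x)\rangle^{2q}-(4/5)^q|p(x)|^{2q}.$$
If $\langle\hat p(x),w_j\rangle^2\ge0.9$ for some $j$ of color $c$, then $P_c(x)>0$. In particular $P_c\not\equiv0$. If $\hat p(x)$ lies in no $C_j$ of color $c$, then $P_c(x)<0$ by (3). The product $P=\prod_cP_c$ is nonzero, has degree $O(E)$, and vanishes wherever $p$ does.

Let $\omega$ be a cell of $P$. Because the list cannot be extended, some $P_c$ is positive at a point of $\omega$, and hence throughout $\omega$. So the connected set $\hat p(\omega)$ lies in the disjoint union of the sets $C_j$ of color $c$, and therefore in a single $C_j$. If $S$ meets $\omega$, then $L_S$ meets $C_j$, so $|\Pi_Sw_j|^2\ge3/4$. By (1), at most $\frac43\cdot8nh/N$ sets do so. ∎

### 3.3 Computing a balanced tuple

The natural procedure is to shrink $p$ repeatedly in a direction that violates (1) or (2). On its own this need not terminate. For example, if all input sets share a point, then $p$ must vanish there exactly. We use lattice reduction to discover such exact constraints.

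**Proposition 3.4.** *For $\tau$-bit integer input, a balanced tuple of bit size $(E\tau+2)^{O(1)}$ can be computed deterministically in $n(E\tau\log n+2)^{O(1)}$ bit operations.*

*Proof.* We maintain a linearly independent rational tuple $p$. Associated with it are the ellipsoid $\mathcal E=\{\sum_j u_jp_j:|u|\le1\}$, the norm $\|\cdot\|$ with unit ball $\mathcal E$, and the lattice $\Gamma=\mathbb Z^N\cap\operatorname{span}\mathcal E$. Put
$$M=\frac N{8nh}\sum_S\Pi_S+\frac1\Lambda\,\rho ,\qquad\delta=\frac1{20m}.$$
If $M\preceq I$, then $p$ is balanced.

*The algorithm.* Start with the $N$ monomials multiplied by an integer $A$, to be chosen below. In each round, compute an LLL basis $e_1,\dots,e_k$ of $\Gamma$ for the norm $\|\cdot\|$, and do one of the following.

- **Prune.** If some $\|e_j\|>1$, put $a_j=\lfloor1/(N\|e_j\|)\rfloor$ for all $j$. Replace $p$ by the tuple of the nonzero polynomials $a_je_j$.
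- **Shrink.** Otherwise, compute $M$ to accuracy $1/20$ in operator norm. This lets us either certify $M\preceq I$ and stop, or find a unit vector $u$ with $u^TMu\ge3/4$ that is proportional to an integer vector with $O(\log 2N)$-bit entries. In the second case replace $p$ by $(I-\delta uu^T)p$.

Both operations replace $\mathcal E$ by a subset. Pruning decreases $k$, so it occurs at most $N$ times. After pruning, the retained $e_j$ form a basis of the new lattice and lie in the new ellipsoid. Shrinking occurs only when $\Gamma$ has a basis in $\mathcal E$. Hence $\Gamma$ always has a basis in $2\mathcal E$.

*Two potentials.* Let $\mathcal E_S$ and $\mathcal E_0$ be the images of the unit balls under $B_S^T$ and $B_0^T$. Define
$$\Psi=\chi(\mathcal E),\qquad \Phi=\frac N{8nh}\sum_S\chi(\mathcal E_S)+\frac1{m\Lambda}\,\chi(\mathcal E_0).$$
The images under $R_S$ of a basis of $\Gamma$ in $2\mathcal E$ are integer points of $2\mathcal E_S$ that span its span. The $m$-fold products of the basis play the same role for $2^m\mathcal E_0$. So Lemma 2.4 always applies to these ellipsoids. We claim that there is a computable $K=(E\tau+2)^{O(1)}$, independent of $A$, such that:

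(a) $\Phi\ge-K$ at all times;

(b) initially $\Psi=N\log A$ and $\Phi\le\frac N4\log A+K$;

(c) pruning increases $\Phi$ by at most $K$ and decreases $\Psi$ by at most $K$.

Part (a) holds because every ellipsoid contains the origin. For (b), note that initially $\mathcal E_S$ lies in a ball of radius $A\|R_S\|$ in $\mathbb R^h$. Likewise $\mathcal E_0$ lies in a ball of radius $A^mN^{O(1)}$ in dimension at most $m^dN$. Each of the two terms of $\Phi$ thus contributes at most $\frac N8\log A+K/2$.

For (c), the inclusion of the new ellipsoid in the old one means that the new tuple is $Cp$ for a matrix $C$ of norm at most $1$. Then $B_S$ and $B_0$ become $CB_S$ and $C^{\otimes m}B_0$. So $\mathcal E_S$ and $\mathcal E_0$ are replaced by subsets, their numbers of integer points do not increase, and Lemma 2.4 bounds the increase of $\Phi$. The new value of $\Psi$ is $\sum_{a_j>0}\log a_j$. The old value is at most $k^2+\sum_j\log(1/\|e_j\|)$, and $1/\|e_j\|\le2N\max(a_j,1)$. This proves (c).

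*The effect of shrinking.* Put $C=I-\delta uu^T$. Then $C^2=I-\gamma uu^T$ with $\gamma=2\delta-\delta^2\le1/(10m)$. The spans of all the ellipsoids are unchanged, and $\Psi$ decreases by $-\frac12\log(1-\gamma)\le0.56\gamma$. The change in $\chi(\mathcal E_S)$ is
$$\tfrac12\log\det\big(\Pi_SC^2|_{L_S}\big)=\tfrac12\log\big(1-\gamma|\Pi_Su|^2\big)\le-\tfrac\gamma2\,|\Pi_Su|^2.\tag{4}$$

Let $J$ be the sum, over the $m$ tensor factors, of $uu^T$ acting on that factor. On the eigenspace $J=j$, the operator $I-(C^2)^{\otimes m}$ equals $1-(1-\gamma)^j\ge0.9\gamma j$. By symmetry, $\operatorname{tr}(\Pi_0J)=m\,u^T\rho u$. Using $\log\det X\le\operatorname{tr}(X-I)$, the change in $\chi(\mathcal E_0)$ is
$$\tfrac12\log\det\big(\Pi_0(C^2)^{\otimes m}|_{L_0}\big)\le-0.45\,\gamma m\,u^T\rho u .$$
Altogether $\Phi$ decreases by at least $0.45\gamma\,u^TMu\ge0.33\gamma$. In particular, shrinking does not decrease $\Psi-2\Phi$.

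*Termination.* By (a)–(c), at all times $\Psi\ge\frac N2\log A-(3N+4)K$. Choose $A$ with $14K<\log A=O(K)$. Then $\Psi$ stays positive, so pruning never produces the empty tuple. The bounds on $\Phi$ also show that there are $O(NK)$ shrinking steps. Hence the algorithm stops with a balanced tuple.

After pruning, the coefficients of $p$ are integers of absolute value at most $A$. Each shrinking step adds $O(\log 2N)$ bits to them, over a common denominator. We always start LLL from the lattice basis obtained at the last pruning, or from the monomials. Each $\Pi_S$ is computed exactly and rounded before it is added to $M$. The bounds on bit size and running time follow. ∎

Choose $E=\lfloor D/C\rfloor$ for a large constant $C$; for $D<C$ the polynomial $P=1$ suffices. We have $h/N=O(E^{g-d})$. Once $P$ is known, Proposition 2.1 gives its cells and, for each $S$ separately, the cells that $S$ meets. Combining Propositions 3.3 and 3.4 gives our main result.

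**Theorem 3.5.** *Let $\mathcal S$ consist of $n\ge2$ semi-algebraic sets in $\mathbb R^d$, each of dimension at most $g$ and complexity at most $b$, defined by polynomials with $\tau$-bit integer coefficients. For every $D\ge2$, a deterministic algorithm computes a nonzero polynomial $P$ of degree at most $D$ such that each cell of $P$ meets $O(n/D^{d-g})$ members of $\mathcal S$. It also computes a description of each cell and the list of sets meeting it. It uses $n(D\tau\log n)^{O(1)}$ bit operations.*

## 4 Partitioning on the Real RAM

For arbitrary real input there is no lattice to work with. We show that (1) can still be achieved, up to a constant factor. One linear system yields a starting tuple from which polynomially many shrinking steps suffice, regardless of the magnitudes of the input numbers.

### 4.1 A robust subspace design

Put $t=2nh+1$, and identify $\mathbb R^t$ with the polynomials in one variable $z$ of degree less than $t$. For $1\le i\le n$, let $H_i$ be the subspace of multiples of $(z-i)^{2N}$. In this subsection, a *moderate* quantity is one bounded by $2^{(tN)^{O(1)}}$.

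**Lemma 4.1.** *There is an $\eta\in(0,1/2)$, with $1/\eta$ moderate, such that the following holds. Let $U\subseteq\mathbb R^t$ have dimension $a\le N$. Let $K_i\subseteq H_i$ be subspaces all of whose unit vectors are within distance $\eta$ of $U$. Then $\sum_i\dim K_i\le at/N$.*

*Proof.* We may assume $a\ge1$. Let $w$ be the Wronskian of an orthonormal basis of $U$. Up to sign it does not depend on the basis, and $\deg w<at$.

We first show that $1/|w|$ is moderate, where $|w|$ is the norm of the coefficient vector. For an $a$-element set $I\subseteq\{0,\dots,t-1\}$, let $\pi_I$ be the corresponding minor of the basis, and let $\Sigma I$ be the sum of its elements. Then $\sum_I\pi_I^2=1$. The function $s\mapsto\max_I(\log_2|\pi_I|+s\,\Sigma I)$ has at most $t^2$ breakpoints. So for any $Q\ge1$ there are an $s\in[Q,\,2Q(t^2+1)]$ and an $I$ that attains the maximum throughout $[s-Q,s+Q]$.

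Take the basis $f_i=z^i+\sum_{j\notin I}c_{ij}z^j$, $i\in I$, of $U$. By Cramer's rule, $|c_{ij}|=|\pi_{I-i+j}/\pi_I|$. Maximality at $s\pm Q$ gives $|c_{ij}|2^{s(j-i)}\le2^{-Q}$. Thus $2^{-si}f_i(2^sz)$ differs from $z^i$ by at most $2^{-Q}$ in each coefficient.

The Wronskian of the monomials $z^i$, $i\in I$, at $z=1$ is a nonzero integer. For a suitable $Q=t^{O(1)}$, the perturbed Wronskian at $z=1$ therefore has absolute value at least $1/2$. Undoing the scaling and using $\Sigma J\ge\binom a2$ for all $J$,
$$|w(2^s)|\ge\tfrac12|\pi_I|\,2^{s(\Sigma I-\binom a2)}\ge\tfrac12\max_J|\pi_J|\ge2^{-t-1}.$$
Hence $1/|w|$ is moderate.

Now let $k_i=\dim K_i$. Choose an orthonormal basis of $U$ whose first $k_i$ vectors span the projection of $K_i$ to $U$. Each of them is within $2\eta$ of $K_i$. Replacing them by their nearest points in $K_i$ changes $w$ by at most a moderate multiple of $\eta$. It also makes $k_i$ columns of the Wronskian matrix divisible by $(z-i)^N$. So the derivatives of $w$ at $i$ of order less than $k_iN$ are bounded by a moderate multiple of $\eta$.

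If $N\sum_ik_i\ge at$, these derivatives determine $w$. The map from $w$ to the derivatives is then an injective integer matrix with moderate entries, so $|w|$ is at most a moderate multiple of $\eta$. For small enough $\eta$ this is a contradiction. ∎

**Proposition 4.2.** *For arbitrary real input, a nonzero tuple $p$ with $\sum_S\Pi_S\preceq(24nh/N)I$ can be computed in $(nE+1)^{O(1)}$ arithmetic operations.*

*Proof.* Write $\mathcal S=\{S_1,\dots,S_n\}$. Find a nonzero $F(z,x)=\sum_{j<t}z^jp_j(x)$, with $p_j\in V$, such that
$$R_{S_i}\big(\partial_z^\ell F(i,\cdot)\big)=0\qquad(1\le i\le n,\ 0\le\ell<2N).$$
This is possible because there are $2nhN$ linear equations in $tN$ unknowns. Let $W\subseteq\mathbb R^t$ be the column space of the coefficient matrix of $p=(p_0,\dots,p_{t-1})$. Then $\dim W\le N$, and the subspaces $L_i=L_{S_i}$ of this initial tuple satisfy $L_i\subseteq H_i\cap W$.

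Put $\mu=t/N$, and let $G=\sum_S\Pi_S$ for the current tuple. Let $u$ be the direction of a longest column of $G^j$, where $j=\lceil\log_2t\rceil$. Then $u\in W$ and $u^TGu\ge\|G\|/2$. If $u^TGu<4\mu$, or if $G=0$, stop; in this case $\|G\|\le8\mu\le24nh/N$. Otherwise replace $p$ by $(I-\frac12uu^T)p$ and repeat.

Let $C$ be the product of the first $T$ of these matrices. It has norm at most $1$ and determinant $2^{-T}$, it preserves $W$, and it is the identity on $W^\perp$. Let $\sigma_{ij}$ be the singular values of $C|_{L_i}$. Applying (4) with $\gamma=3/4$ at each step gives
$$\sum_{i,j}\log(1/\sigma_{ij})\ge\tfrac32\mu T.\tag{5}$$

For $0<\sigma\le1$, let $U_\sigma\subseteq W$ be spanned by the right singular vectors of $C$ with singular value less than $\sigma$. A unit vector $v$ with $|Cv|<\eta\sigma$ is within $\eta$ of $U_\sigma$. So Lemma 4.1 gives
$$\#\{(i,j):\sigma_{ij}<\eta\sigma\}\le\mu\dim U_\sigma.$$
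Integrating against $d\sigma/\sigma$ over $(0,1]$ yields
$$\sum_{i,j}\log(1/\sigma_{ij})\le\mu T\log2+nh\log(1/\eta).$$
Comparing this with (5) gives $T=O(N\log(1/\eta))$. ∎

### 4.2 Sampling and cutting the sphere

Consider the ranges $\{S\in\mathcal S:S\cap\{Q>0\}\ne\emptyset\}$ with $\deg Q\le2E$. As in [1, Section 3], their VC dimension is $E^{O(1)}$. Indeed, for fixed $S$, singly exponential quantifier elimination [7] describes the set of such $Q$ by $2^{E^{O(1)}}$ polynomials of degree $E^{O(1)}$, and Proposition 2.2 applies. Here and below we assume $E\ge2$.

Draw a sample of $\mathcal S$ of size $E^{O(1)}$ that estimates all these ranges to within $h/N$, and apply Proposition 4.2 to the sample. For every unit vector $u$, the set
$$O_u=\{x:\langle u,p(x)\rangle^2>\tfrac12|p(x)|^2\}$$
meets at most a fraction $48h/N$ of the sample. It therefore meets at most $49nh/N$ members of $\mathcal S$.

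Next, let $\xi$ be a random vector whose coordinates are independent sums of $\ell$ random signs, for a large constant $\ell$. By the two-dimensional Berry–Esseen theorem, $\xi^\perp$ strictly separates any two given unit vectors at angle $\pi/4$ with probability at least $1/4-O(\ell^{-1/2})\ge1/5$. The ranges
$$\{\xi:\langle\xi,p(x)\rangle\langle\xi,p(x')\rangle<0\},\qquad(x,x')\in\mathbb R^{2d},$$
have VC dimension $O(\log E)$ by Proposition 2.2. So with probability at least $0.9$, a list of $O(\log E)$ independent vectors $\xi_j$ separates every pair $\hat p(x),\hat p(x')$ at angle $\pi/4$.

Put $P=|p|^2\prod_j\langle\xi_j,p\rangle$, omitting any factor that vanishes identically. Let $\omega$ be a cell of $P$ and let $u\in\hat p(\omega)$. The connected set $\hat p(\omega)$ has no point at angle $\pi/4$ from $u$, so $\omega\subseteq O_u$.

Finally, we compute the sets meeting each cell in $nE^{O(1)}$ time, and start again if the crossing bound or the nonvanishing of $P$ fails. The expected number of attempts is $O(1)$. Taking $E=D$ proves the following.

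**Theorem 4.3.** *Let $\mathcal S$ consist of $n$ semi-algebraic sets in $\mathbb R^d$, each of dimension at most $g$ and complexity at most $b$, with arbitrary real coefficients. For every $D\ge2$, one can compute a nonzero polynomial of degree $O(D\log D)$, each of whose cells meets $O(n/D^{d-g})$ members of $\mathcal S$. The polynomial, its cells, and the sets meeting each cell are computed in expected time $nD^{O(1)}$ on the real RAM.*

## 5 Covering by Regions of Constant Complexity

The cells constructed so far can be complicated, and they do not cover $Z(P)$. We now cover all of $\mathbb R^d$ by simple sets. The argument is independent of Sections 3 and 4.

Let $Z\subseteq\mathbb R^d$ be a connected semi-algebraic analytic manifold of dimension $e$ and constant complexity. Let $f_1,\dots,f_s$ be polynomials of degree at most $b$, none identically zero on $Z$. Let $Z^\circ\subseteq Z$ be the set where none of them vanishes, and let $\ell=O(1)$ be the dimension of their linear span.

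**Labels and scores.** For a basis $I=(i_1,\dots,i_\ell)$ of this span chosen among the $f_j$, write $y_k=f_{i_k}$ and $f_j=\sum_kc_{jk}y_k$. On $Z^\circ$ define
$$\beta_{jk}=\frac{c_{jk}y_k}{f_j},\qquad\Delta_I=\frac{|\det(y_1,\dots,y_\ell)|}{|y_1\cdots y_\ell|},\qquad\Delta^*=\max_I\Delta_I .$$
The determinant is that of the coefficient vectors in a fixed basis of the span. We have $\sum_k\beta_{jk}=1$. Replacing $i_k$ by $j$ multiplies $\Delta_I$ by $|\beta_{jk}|$, so $\Delta_I|\beta_{jk}|\le\Delta^*$.

Put $\delta=1/(32\ell^3)$ and $\nu=\binom\ell2$, and fix an integer $\kappa$ with $2^{-\kappa}\le\delta^\nu/2$. A *label* $\lambda$ consists of a basis $I$ and, for each pair $k<l$, an entry $j_{kl}\in\{1,\dots,s\}\cup\{*\}$. There are $s^{O(1)}$ labels when $s\ge2$. The *score* of $\lambda$ is
$$\sigma_\lambda=\Delta_I^{\kappa+2\nu}\prod_{k<l}\theta_{kl},\qquad\theta_{kl}=\begin{cases}\delta,&j_{kl}=*,\\|\beta_{jk}\beta_{jl}|,&j_{kl}=j.\end{cases}$$
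We say that $\lambda$ is *good* at $x$ if $\sigma_\lambda(x)$ is at least half of the largest score at $x$.

**Lemma 5.1.** *Suppose one label is good at every point of a connected set $U\subseteq Z^\circ$. Then $U$ is covered by $O(1)$ constant-complexity subsets of $Z$, on each of which every $f_j$ has constant sign.*

*Proof.* The largest score is at least $\delta^\nu(\Delta^*)^{\kappa+2\nu}$, while $\sigma_\lambda\le\Delta_I^\kappa(\Delta^*)^{2\nu}$. Hence $\Delta_I\ge\Delta^*/2$, and $|\beta_{jk}|\le2$ on $U$ for all $j,k$. Comparing with labels that differ only in $j_{kl}$ gives
$$\theta_{kl}\ge\tfrac12\max\big(\delta,\ \max_j|\beta_{jk}\beta_{jl}|\big).$$

Call the pair $k,l$ *tied* if $j_{kl}\ne*$. For a tied pair and $j=j_{kl}$, the ratio $|\beta_{jk}/\beta_{jl}|$ stays in $[\delta/8,8/\delta]$. So $|y_k/y_l|$ varies on $U$ by a bounded factor. For an untied pair, $|\beta_{jk}\beta_{jl}|\le2\delta$ for every $j$. Call the connected components of the graph of tied pairs *blocks*.

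Fix $j$. At each point of $U$, some $k$ has $|\beta_{jk}|\ge1/\ell$. Every $l$ outside the block of $k$ then has $|\beta_{jl}|\le2\ell\delta<1/\ell$. So this block is determined by the point. The sets of points that determine the various blocks are disjoint and closed in $U$. As $U$ is connected, the block is the same throughout $U$; call it $B(j)$.

Split $U$ into $O(1)$ parts $U'$, on each of which every ratio $|y_l/y_k|$ within a block varies by a factor of at most $1+1/(4\ell)$. Let $\widehat U'$ be the set of points of $Z$ at which each $y_k$ has the same sign as on $U$, and each ratio $y_l/y_k$ lies in the closed convex hull of its values on $U'$. This set contains $U'$ and has constant complexity.

Fix $x_0\in U'$ and $k\in B(j)$, and put $\phi=|f_j(x_0)/y_k(x_0)|>0$. Write
$$f_j/y_k=\sum_lt_l,\qquad t_l=c_{jl}y_l/y_k=\beta_{jl}f_j/y_k .$$
For $l\in B(j)$ we have $|t_l(x_0)|\le2\phi$, so $|t_l-t_l(x_0)|\le\phi/(2\ell)$ on $U'$. It follows that $|f_j/y_k|\le\ell\max_{l\in B(j)}|t_l|\le4\ell\phi$ on $U'$. For $l\notin B(j)$ we then get $|t_l|\le2\ell\delta\cdot4\ell\phi=\phi/(4\ell)$ on $U'$.

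Thus every $t_l$ is within $\phi/(2\ell)$ of $t_l(x_0)$ on $U'$. Each $t_l$ is a constant multiple of one ratio, so the same holds on $\widehat U'$. Hence $f_j/y_k$ stays within $\phi/2$ of its value at $x_0$, and $f_j$ has constant sign on $\widehat U'$. ∎

**Isolating a label.** It remains to cover $Z^\circ$ by few connected sets, each with one good label.

**Lemma 5.2.** *For $s\ge2$, the set $Z^\circ$ is covered by $O(s^e\log^{e+1}s)$ connected semi-algebraic sets, on each of which one label is good everywhere.*

*Proof.* Each score is a constant times a product of $\kappa+2\nu$ functions $\Delta_{I'}$. So for a positive integer $q$, the function
$$g_\lambda=\Big(\sigma_\lambda\prod_jf_j^{\kappa+2\nu}\Big)^{2q}$$
is a polynomial of degree $O(sq)$. We take $q=\lceil C\log s\rceil$ for a large constant $C$.

Choose independent weights $w_\lambda=4^{\xi_\lambda}$, where $\Pr[\xi_\lambda\ge i]=2^{-i}$ for integers $i\ge0$. For $z\ge1$, the probability $\Pr[w_\lambda\ge z]$ lies between $\frac12z^{-1/2}$ and $z^{-1/2}$. Put
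$$G_w=2\sum_\lambda(w_\lambda g_\lambda)^2-\Big(\sum_\lambda w_\lambda g_\lambda\Big)^2 .$$

We claim that $\Pr[G_w(x)>0]\ge1/48$ for each $x\in Z^\circ$. Rescale the values at $x$ so that $\sum_\lambda\sqrt{g_\lambda}=1$. Then $\Pr[w_\lambda g_\lambda\ge144]\ge\sqrt{g_\lambda}/24$, and
$$\mathbb E\min(w_\lambda g_\lambda,144)\le\int_0^{144}\sqrt{g_\lambda/z}\,dz=24\sqrt{g_\lambda}.$$
For fixed $\lambda$, Markov's inequality shows that the terms other than $w_\lambda g_\lambda$ sum to less than $48$ with probability at least $1/2$. Consider the event that this happens and that $w_\lambda g_\lambda\ge144$. These events are disjoint for different $\lambda$, their probabilities sum to at least $1/48$, and each implies $G_w(x)>0$. This proves the claim.

The ranges $\{w:G_w(x)>0\}$, for $x\in\mathbb R^d$, have VC dimension $O(\log s)$ by Proposition 2.2. So with probability at least $0.9$, the sets $Z^\circ\cap\{G_w>0\}$ for $O(\log s)$ independent vectors $w$ cover $Z^\circ$. If $C$ is large, then with probability at least $0.9$ all the weights drawn are at most $4^q$.

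Applying Proposition 2.2 to $G_w\prod_jf_j^2$ shows that each of these sets has $O((s\log s)^e)$ components. Where $G_w>0$, one term $w_\lambda g_\lambda$ exceeds half of the sum. By continuity, this $\lambda$ is constant on each component. There $g_\lambda\ge4^{-q}\max_{\lambda'}g_{\lambda'}$, which says that $\lambda$ is good. ∎

**Proposition 5.3.** *Given $s\ge2$ polynomials of degree at most $b$, the space $\mathbb R^d$ can be covered by $O(s^d\log^{d+1}s)$ sets of constant complexity, on each of which all the polynomials have constant sign. The cover can be computed in expected time $s^{O(1)}$.*

*Proof.* We prove the bound $O(s^e\log^{e+1}s)$ for a manifold $Z$ as above, by induction on $e$. The case $e=0$ is trivial. Discard the polynomials that vanish identically on $Z$. Lemmas 5.1 and 5.2 take care of $Z^\circ$.

Each remaining set $Z\cap Z(f_j)$ has dimension less than $e$. It splits into $O(1)$ connected analytic manifolds of constant complexity [21, Section 2.9]. By induction, these contribute $O(s\cdot s^{e-1}\log^es)$ sets in total.

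Every step, including the test that the chosen weights give a cover, involves $s^{O(1)}$ polynomials of degree $s^{O(1)}$ in $O(1)$ variables. So Proposition 2.1 gives the running time. The interval endpoints defining the sets $\widehat U'$ are algebraic over the input and are represented as in [7]. ∎

For sets $\Delta$ of a fixed constant complexity, the ranges $\{S\in\mathcal S:S\text{ crosses }\Delta\}$ have bounded VC dimension. Draw a sample of $O(r\log r)$ sets that meets every such range with more than $n/r$ members. Apply Proposition 5.3 to the polynomials defining the sample. No sampled set crosses any of the resulting regions, so each region is crossed by at most $n/r$ input sets. We check this bound directly and resample if it fails.

**Theorem 5.4.** *Let $\mathcal S$ consist of $n$ semi-algebraic sets of complexity at most $b$ in $\mathbb R^d$, and let $2\le r\le n$. Then $\mathbb R^d$ can be covered by $O(r^d\log^{2d+1}r)$ semi-algebraic sets of constant complexity, each crossed by at most $n/r$ members of $\mathcal S$. These sets and their crossing lists can be computed in expected time $nr^{O(1)}$ on the real RAM.*

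**Remark.** At least $\Omega(r^d)$ sets are necessary. For $n$ halfspaces in general position, a set crossed by at most $n/r$ of them meets only $O((n/r)^d)$ of the $\Theta(n^d)$ cells of the arrangement.

## 6 Conclusion

A partitioning polynomial attaining Guth's bound can be computed in deterministic polynomial time. Two questions remain.

(i) Can Guth's bound be attained with degree $D$ in time $nD^{O(1)}$ on the real RAM? By the proof of Proposition 3.3, it would suffice to achieve (1) and (2) simultaneously in that model. The linear system of Section 4 does not capture (2), which involves products of the $p_j$.

(ii) Can the logarithmic factor in Theorem 5.4 be removed, and can the sets be made disjoint?
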